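\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\Lm}{\Lambda}
\newcommand{\Dl}{\Delta}
\newcommand{\sg}{\sigma}
\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Ap}{{\mathbb A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\hull}{\operatorname{hull}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{df}[thm]{Definition}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{sas}[thm]{Standing Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Measurable rigidity of $\Z^k$ actions associated to higher rank graphs}
\author{Claude}
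\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The two-sided path space of a finite irreducible $k$-graph carries an action of $\Z^k$ and an invariant Parry measure. For $k$-graphs satisfying a convexity condition, we show that measurable isomorphisms of these actions are topological conjugacies, provided that there is no factor of rank one. No algebraic structure is assumed. Hence the stable Ruelle algebra is, up to strong Morita equivalence, an invariant of the measure-preserving action. The action associated to a Latin square of prime order determines the square. The action associated to a group acting freely and cocompactly on the vertices of an $\tilde A_2$ building determines both the building and the group.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A finite irreducible directed graph gives rise to a topological Markov shift with a distinguished invariant measure, the Parry measure. The resulting measure-preserving system retains almost nothing of the graph. In the primitive case it is a Bernoulli shift \cite{fo}, and so is classified by its entropy. For instance, the matrices $(4)$ and $\left(\begin{smallmatrix}1&3\\3&1\end{smallmatrix}\right)$ give isomorphic systems, although their Cuntz-Krieger algebras have $K_0$-groups $\Z/3$ and $(\Z/3)^2$. Commuting automorphisms of a compact abelian group behave quite differently. Kitchens and Schmidt \cite{ks} and Katok, Katok and Schmidt \cite{kks} proved, for large classes of such actions, that every measurable isomorphism is affine. Further results for zero dimensional groups appear in \cite{bs,e}, and for arithmetic homogeneous spaces in \cite{el}. All of these theorems rely on the algebraic structure of the underlying space.

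Kumjian and Pask \cite{kp2} associated to a $k$-graph $\Lm$ an action of $\Z^k$ on its two-sided path space $\Lm^\Dl$. For $\Lm$ finite and irreducible they constructed a Parry measure and a stable Ruelle algebra $R_s$, and showed that $R_s$ is strongly Morita equivalent to $C^*(\Lm)$. Topological conjugacy of these actions was studied in \cite{cr}. We ask how much of $\Lm$ can be recovered from the measure-preserving action alone. A $k$-graph is a combinatorial object, and as a rule there is no algebraic structure to work with. This is already so for the examples which motivated the theory, those of Robertson and Steger \cite{rs}, when the building is exotic. We prove a rigidity theorem for the $k$-graphs that we call \emph{polyhedral}. Roughly, this means that two paths which agree on a connected set also agree on its convex hull, taken with respect to finitely many rational directions. The notion is modelled on the polygonal shifts of Franks and Kra \cite{fk}. It covers the $k$-graphs of Latin squares, of $\tilde A_2$ buildings and of lattices in products of trees. To our knowledge, isomorphism rigidity was not previously known for these families outside the algebraic cases.

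Section \ref{prelim} fixes notation, introduces polyhedral subshifts and records two facts about conditional entropy.

In section \ref{half} we attach an entropy to each of the distinguished half-spaces. We show that these entropies add up to the entropy of the shift, and that a function which is measurable with respect to every distinguished half-space is locally constant. The method goes back to Milnor's entropy geometry \cite{mi} (see also \cite{bl}). For algebraic actions, half-space entropies and their addition formula are due to Einsiedler and Ward \cite{ew}, and the independence that we extract from the formula is a counterpart of the product lemma of Einsiedler and Katok \cite{ek}.

Section \ref{rigid} contains the rigidity theorem. Ergodicity along the boundary of a half-space forces conditional measures to be uniform, an idea familiar from the work of Rudolph \cite{ru} and, for permutive automata, from \cite{hmm,pi}. We use it to show that a certain sequence of entropies, which tends to zero, must eventually vanish. This takes the place of the translation invariance used in the algebraic case.

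In sections \ref{latin} and \ref{build} we determine all measurable isomorphisms within two families of examples. For buildings the argument uses groups of projectivities, as does the study of the singular Cartan flow by Bader, Caprace and L\'ecureux \cite{bcl}.

Our main results are as follows. Let $\Lm$ be a finite irreducible polyhedral $k$-graph, and give $\Lm^\Dl$ its Parry measure.
\begin{itemize}
\item[(i)] Every measurable equivariant map from $\Lm^\Dl$ to a polyhedral subshift is almost everywhere equal to a continuous map if and only if $\Lm^\Dl$ has no topological factor of rank one (see Theorem \ref{main}).
\item[(ii)] In that case, every measurable isomorphism onto the action of another polyhedral $k$-graph is a conjugacy, and the two $k$-graph $C^*$-algebras are strongly Morita equivalent (see Corollary \ref{morita}).
\item[(iii)] The actions of two Latin squares of prime order are measurably isomorphic if and only if the squares are isomorphic (see Theorem \ref{latinthm}).
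\item[(iv)] Every measurable isomorphism between the actions of two $\tilde A_2$ lattices is induced, up to a shift, by an isomorphism of buildings which conjugates one lattice onto the other (see Theorem \ref{mostow}).
\end{itemize}
In (iv) the lattices are assumed to be type rotating and to act freely on vertices. We do not treat arbitrary $k$-graphs, and Remark \ref{six} shows that (i) is false for them.

\section{Preliminaries}\label{prelim}

Here we recall the path space and its Parry measure from \cite{kp2}, define the subshifts that we shall study, and collect what we need from entropy theory.

We order $\Z^k$ coordinatewise, write $e_1,\dots,e_k$ for its standard basis, and set $e=e_1+\dots+e_k$ and $B_\rho=\{n:-\rho e\le n\le \rho e\}$. A subset of $\Z^k$ is \emph{connected} if any two of its points are joined within it by steps $\pm e_i$. A \emph{form} is a surjective homomorphism $\chi:\Z^k\to\Z$.

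A \emph{$k$-graph} \cite{kp1} is a countable category $\Lm$ with a functor $d:\Lm\to\N^k$ such that each $\lambda$ of degree $m+n$ is uniquely a product $\lambda_1\lambda_2$ with $d(\lambda_1)=m$ and $d(\lambda_2)=n$. We write $\Lm^n=d^{-1}(n)$, and $r,s:\Lm\to\Lm^0$ for range and source. The \emph{two-sided path space} $\Lm^\Dl$ consists of the families $x(m,n)\in\Lm^{n-m}$, indexed by $m\le n$ in $\Z^k$, such that $x(l,m)x(m,n)=x(l,n)$. The shift is given by $\sg^p(x)(m,n)=x(m+p,n+p)$. A \emph{Parry measure} is a probability measure $\mu$ on $\Lm^\Dl$ satisfying
\begin{equation}\label{parry}
\mu\{x:x(n,n+d(\lambda))=\lambda\}=\theta^{-d(\lambda)}a(r(\lambda))\,b(s(\lambda))
\end{equation}
for some $\theta\in(0,\infty)^k$ and $a,b:\Lm^0\to(0,\infty)$. Such a measure is invariant and has full support.

\begin{sas}
Each $\Lm^n$ is finite and is mapped onto $\Lm^0$ by both $r$ and $s$, and $\Lm^\Dl$ is equipped with a Parry measure $\mu$.
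\end{sas}

By \cite[Proposition 4.2]{kp2}, a Parry measure exists whenever $\Lm$ is irreducible.

\begin{lem}\label{markov}
Let $w\in\N^k$ and $f\in L^2(\mu)$. Suppose that $f$ is almost everywhere a function of $(x(m,w))_{m\le w}$, and also almost everywhere a function of $(x(-w,n))_{n\ge-w}$. Then $f$ is almost everywhere a function of $x(-w,w)$.
\end{lem}

\begin{proof}
For a path $\alpha\lambda\beta$ with $\lambda=x(-w,w)$ fixed, the right side of (\ref{parry}) is a function of $\alpha$ times a function of $\beta$. So the two families are independent given $x(-w,w)$. Thus $f$ is conditionally independent of itself given $x(-w,w)$.
\end{proof}

A \emph{subshift} is a closed shift invariant set $X\subset A^{\Z^k}$, where $A$ is finite. We regard $\Lm^\Dl$ as a subshift by putting $x_n=x(n,n+e)\in\Lm^e$. For $F\subset\Z^k$, let $\cX_F$ be the $\sigma$-algebra generated by the coordinates in $F$. We abbreviate $\cX_{\{n:\chi(n)\le t\}}$ to $\cX_{\chi\le t}$. Following \cite{bl}, we say that $F$ \emph{codes} $F'$ if points of $X$ that agree on $F$ agree on $F'$. By compactness, this implies $\cX_{F'}\subset\cX_F$.

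\begin{df}\label{poly}
A subshift $X$ is polyhedral if there are a finite set $\cR$ of forms, called roots, and an integer $\rho\ge0$ such that, for every nonempty connected $F\subset\Z^k$, the set $F+B_\rho$ codes
$$
\hull(F)=\{n\in\Z^k:\chi(n)\le\sup\chi(F)\text{ for all }\chi\in\cR\}.
$$
A $k$-graph $\Lm$ is polyhedral if $\Lm^\Dl$ is.
\end{df}

The condition persists when $\cR$ or $\rho$ is enlarged, so a product of two polyhedral subshifts is polyhedral. It is also preserved, with the same roots, by conjugacy. Indeed, if a conjugacy and its inverse are block codes of radius $j$, then $\hull(F+B_j)\supset\hull(F)+B_j$, and so $\rho+2j$ will serve in place of $\rho$.

\begin{rem}
Suppose that each commuting square in $\Lm$ is determined by any two adjacent sides, as happens for the $k$-graph of a lattice acting freely on a product of $k$ trees. If two paths agree on a box and on one edge projecting from it, then by filling in squares we see that they agree on the enlarged box. So $\Lm$ is polyhedral, and the roots are the coordinate forms and their negatives. Other examples occupy sections \ref{latin} and \ref{build}.
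\end{rem}

Inclusions between $\sigma$-algebras are understood modulo null sets. The conditional entropy $H(\cG\mid\cF)$ is the supremum of $H(\xi\mid\cF)$ over finite $\cG$-measurable partitions $\xi$. We use without comment the chain rule, monotonicity, and the fact that $H(\xi\mid\cF_n)\to H(\xi\mid\bigvee\cF_n)$ when $\xi$ is finite and the $\cF_n$ increase (see \cite{ro}).

\begin{lem}\label{indep}
If $\cF\subset\cF'$ and $H(\cG\mid\cF)=H(\cG\mid\cF')<\infty$, then $E(f\mid\cF\vee\cG)=E(f\mid\cF)$ for every $f\in L^2(\cF')$.
\end{lem}

\begin{proof}
For a finite $\cG$-measurable partition $\xi$ we have $H(\cG\mid\cF)=H(\xi\mid\cF)+H(\cG\mid\cF\vee\xi)$, and likewise for $\cF'$. Neither term increases when $\cF$ is replaced by $\cF'$, so $H(\xi\mid\cF)=H(\xi\mid\cF')$. Hence $\xi$ is independent of $\cF'$ given $\cF$.
\end{proof}

\begin{lem}\label{gap}
Let a countable group act on a standard probability space, preserving the measure and two $\sigma$-algebras $\cF\subset\cG$ with $H(\cG\mid\cF)<\infty$.
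\begin{itemize}
\item[(i)] If every invariant set of positive measure has measure at least $\delta$, then $H(\cG\mid\cF)$ is either $0$ or at least $\delta\log2$.
\item[(ii)] If the action is ergodic, then $H(\cG\mid\cF)$ is the logarithm of an integer.
\end{itemize}
\end{lem}

\begin{proof}
Let $m(x)$ be the mass of the $\cG$-atom of $x$ for the conditional measure on the $\cF$-atom of $x$. Then $H(\cG\mid\cF)=-\int\log m$, so $m>0$ almost everywhere, and $m$ is an invariant function. If $m>1/2$ almost everywhere, then almost every conditional measure is carried by one atom, and $m=1$. Otherwise $\{m\le1/2\}$ has measure at least $\delta$. This proves (i). In the ergodic case $m$ is constant, and $1/m$ is the number of atoms.
\end{proof}

\section{Half-spaces}\label{half}

In this section we compare the half-spaces of a polyhedral subshift with the past of a single shift $\sg^v$. Let $X$ be polyhedral, with $\cR$ and $\rho$ as in Definition \ref{poly}. Until Corollary \ref{local}, $\mu$ may be any invariant probability measure on $X$.

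Call $v\in\Z^k\setminus\{0\}$ \emph{regular} if no root vanishes on it, and put $\cR_v=\{\chi\in\cR:\chi(v)>0\}$. Fix a regular $v$ and a finite connected set $\gamma$ containing $0$ and $v$. Set
$$
\ell=\bigcup_{j\ge1}(\gamma-jv),\qquad D=\ell+B_\rho .
$$
Then $\ell$ is connected and contains $-\N v$. Also $D\subset D+v$, and the difference is finite.

\begin{lem}\label{coding}
\begin{itemize}
\item[(i)] If $P\subset\Z^k$ is finite and nonempty, then $D+P$ codes
$$
C(P)=\{n:\chi(n)\le\max\chi(P)\text{ for all }\chi\in\cR_v\}.
$$
\item[(ii)] If $\chi\in\cR_v$, $p\in\Z^k$ and $t\in\Z$, then $\{\chi\le t\}\cup(D+p)$ codes $\{\chi\le\chi(p)\}$.
\end{itemize}
\end{lem}

\begin{proof}
Roots outside $\cR_v$ are unbounded above on $\ell$, so $\hull(\ell+p)\supset C(\{p\})$. This proves (i) for a single point. In general, take a finite connected set containing $P$ and let $G$ be its translate by $-jv$. For large $j$ we have $G+B_\rho\subset C(\{p\})$ for some $p\in P$. The set $F=G\cup(\ell+P)$ is connected and $D+P$ codes $F+B_\rho$. Since $\hull(F)\supset C(P)$, assertion (i) follows.

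For (ii), let $G=\{\chi\le t'\}$, with $t'$ so small that $G+B_\rho\subset\{\chi\le t\}$. The set $G$ is connected: a path between two of its points can be pushed into $G$ along a coordinate direction in which $\chi$ decreases. It meets $\ell+p$, and every form other than $\chi$ is unbounded above on it. So $G\cup(\ell+p)$ is connected and its hull contains $\{\chi\le\chi(p)\}$.
\end{proof}

In (ii), only finitely many points of $D+p$ lie outside $\{\chi\le t\}$. Every root belongs to $\cR_v$ or to $\cR_{-v}$, so for each $\chi\in\cR$ the number
$$
h_\chi=H(\cX_{\chi\le1}\mid\cX_{\chi\le0})
$$
is finite.

\begin{pro}\label{sum}
Let $v$ be regular. Then
\begin{equation}\label{formula}
h_\mu(\sg^v)=\sum_{\chi\in\cR_v}\chi(v)\,h_\chi .
\end{equation}
Moreover, for each $t\in\Z$ there is a finite set $W\subset\Z^k$ such that every $f\in L^2(\mu)$ which is $\cX_{\chi\le t}$-measurable for all $\chi\in\cR_v$ is $\cX_{W-\N v}$-measurable.
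\end{pro}

\begin{proof}
If $\cR_v$ is empty, then $D$ codes $\Z^k$ and both assertions are clear. Otherwise write $\cR_v=\{\chi_1,\dots,\chi_l\}$ and set
$$
\cL_i(p)=\cX_{\chi_i\le\chi_i(p)}\vee\cX_{D+p}.
$$
By Lemma \ref{coding}(ii) we have $\cL_i(p+v)=\cL_i(p)\vee\cX_{D+p+v}$. Since $\chi_i$ is bounded above on $D$, the $\sigma$-algebra $\cL_i(p)$ lies between two half-space $\sigma$-algebras whose levels differ by a constant. Therefore
$$
j\,H(\cL_i(p+v)\mid\cL_i(p))=H(\cL_i(p+jv)\mid\cL_i(p))=j\chi_i(v)h_{\chi_i}+O(1),
$$
and letting $j\to\infty$ gives
\begin{equation}\label{step}
H(\cX_{D+p+v}\mid\cL_i(p))=\chi_i(v)h_{\chi_i}.
\end{equation}

Regard the roots as vectors in Euclidean space. For large $N$, choose $p_i\in\Z^k$ within a fixed distance of $N\chi_i/|\chi_i|$. Distinct forms are not positive multiples of one another, so as $N\to\infty$ we have
\begin{equation}\label{apart}
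\chi_i(p_i)\to\infty,\qquad \chi_i(p_i)-\chi_i(p_j)\to\infty\quad(j\ne i).
\end{equation}
Put $U_0=\bigcup_i(D+p_i)$ and $U_i=U_{i-1}\cup(D+p_i+v)$, so that $U_l=U_0+v$. We can write $U_0=W-\N v$ with $W$ finite. By Lemma \ref{coding}(i), the coordinates in $W$ form a generating partition for $\sg^v$. Hence
\begin{equation}\label{chain}
h_\mu(\sg^v)=H(\cX_{U_0+v}\mid\cX_{U_0})=\sum_{i=1}^l H(\cX_{U_i}\mid\cX_{U_{i-1}}).
\end{equation}

For large $N$, (\ref{apart}) shows that $D+p_j+v\subset\{\chi_i\le\chi_i(p_i)\}$ whenever $j\neq i$. Then $\cX_{U_{i-1}}\subset\cL_i(p_i)$, and (\ref{step}) gives
\begin{equation}\label{lower}
H(\cX_{U_i}\mid\cX_{U_{i-1}})\ \ge\ H(\cX_{U_i}\mid\cL_i(p_i))=\chi_i(v)h_{\chi_i}.
\end{equation}
On the other hand, fix $M$. By Lemma \ref{coding}(i) and (\ref{apart}), for large $N$ the set $U_0$ codes $p_i+(B_M\cap\{\chi_i\le0\})$. So
$$
H(\cX_{U_i}\mid\cX_{U_{i-1}})\le H\big(\cX_{D+v}\mid\cX_D\vee\cX_{B_M\cap\{\chi_i\le0\}}\big).
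$$
Since $(D+v)\setminus D$ is finite, the right side tends to $\chi_i(v)h_{\chi_i}$ as $M\to\infty$. The left side of (\ref{chain}) does not depend on $N$, so (\ref{formula}) follows.

Now fix $N$ so large that (\ref{lower}) holds and $\chi_i(p_i)\ge t$ for all $i$. By (\ref{formula}) and (\ref{chain}), each inequality (\ref{lower}) is an equality. A function $f$ as in the statement is $\cL_i(p_i)$-measurable for every $i$, so Lemma \ref{indep} gives $E(f\mid\cX_{U_i})=E(f\mid\cX_{U_{i-1}})$. Thus $E(f\mid\cX_{U_0+v})=E(f\mid\cX_{U_0})$. The same argument applies after translating every $p_i$ by $jv$ with $j\ge0$. Hence $E(f\mid\cX_{U_0+jv})=E(f\mid\cX_{U_0})$ for all $j\geq0$. These $\sigma$-algebras increase to the whole Borel $\sigma$-algebra, so $f=E(f\mid\cX_{U_0})$.
\end{proof}

\begin{cor}\label{local}
Let $\Lm$ be polyhedral and let $\mu$ be a Parry measure on $X=\Lm^\Dl$. For each $t\in\Z$ there is a finite dimensional space $V_t$ of locally constant functions which contains, modulo null sets, every $f\in L^2(\mu)$ that is $\cX_{\chi\le t}$-measurable for all $\chi\in\cR$.
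\end{cor}

\begin{proof}
Choose a regular $v\ge e$ and apply Proposition \ref{sum} to $v$ and to $-v$. We find that $f$ satisfies the hypotheses of Lemma \ref{markov}, for some $w$ that does not depend on $f$. Let $V_t$ be the space of functions of $x(-w,w)$.
\end{proof}

\section{Rigidity}\label{rigid}

We can now prove the main theorem. We first show that the obstruction to rigidity, which is measure theoretic on its face, is detected by continuous functions. We then show that in the absence of this obstruction a measurable equivariant map respects every root half-space.

\begin{df}
A subshift $X$ has a rank one factor if, for some form $\chi$, the continuous functions on $X$ that are invariant under $\ker\chi$ form an infinite dimensional space.
\end{df}

Equivalently, $X$ maps equivariantly onto an infinite compact space on which the action factors through $\Z$. When $k=1$, every infinite subshift has a rank one factor.

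\begin{pro}\label{rankone}
Let $\Lm$ be polyhedral and let $\chi$ be a form. Let $I_\chi\subset L^2(\mu)$ be the space of functions invariant under $\ker\chi$. Then the locally constant invariant functions are dense in $I_\chi$. If $\chi$ and $-\chi$ are not both roots, then $I_\chi$ is finite dimensional.
\end{pro}

\begin{proof}
Let $\chi'$ be a root other than $\pm\chi$. Then $\chi'(w)<0$ for some $w\in\ker\chi$. Approximate $f\in I_\chi$ by a function of finitely many coordinates, and translate by a large multiple of $w$. This shows that $f$ is $\cX_{\chi'\le0}$-measurable.

For $t\ge0$, let $I_{\chi,t}\subset I_\chi$ consist of the functions that are measurable with respect to the coordinates in $\{|\chi|\le t\}$. Conditional expectation onto these coordinates commutes with $\ker\chi$, so $\bigcup_tI_{\chi,t}$ is dense in $I_\chi$. By the first paragraph and Corollary \ref{local}, $I_{\chi,t}\subset V_t$. As $\mu$ has full support, a continuous function that is invariant almost everywhere is invariant. This proves the first assertion.

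For the second, we may assume that $-\chi\notin\cR$. A shift that moves $\{|\chi|\le t\}$ into $\{\chi\le0\}$ then embeds $I_{\chi,t}$ in $V_0$. So $\dim I_\chi\le\dim V_0$.
\end{proof}

By a \emph{measurable equivariant map} between subshifts we mean a Borel map $\Phi$ such that $\Phi\sg^n=\sg^n\Phi$ almost everywhere, for each $n\in\Z^k$.

\begin{pro}\label{key}
Let $X$ and $Y$ be polyhedral subshifts with a common set of roots $\cR$. Let $\mu$ be any invariant probability measure on $X$, and let $\Phi:X\to Y$ be a measurable equivariant map. Suppose that $\chi\in\cR$ and that $\ker\chi$ has finitely many ergodic components in $(X,\mu)$. Then there is $t\in\Z$ such that $\Phi^{-1}(\cY_{\chi\le0})\subset\cX_{\chi\le t}$.
\end{pro}

\begin{proof}
Give the polyhedral subshift $Z=X\times Y$ the image of $\mu$ under $x\mapsto(x,\Phi(x))$. This identifies $Z$ with $X$ as a measure-preserving system. Write $h^X_\chi$ and $h^Z_\chi$ for the half-space entropies of the two subshifts.

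For the moment let $\chi$ be an arbitrary root, and put
$$
\cX_n=\cX_{\chi\le n},\qquad \cZ_n=\cX_n\vee\Phi^{-1}(\cY_{\chi\le n}).
$$
For $n\ge0$ define
\begin{align*}
a_n&=H(\cX_{n+1}\mid\cZ_0\vee\cX_n),\\
b_n&=H(\cZ_1\mid\cZ_0\vee\cX_n),\\
c_n&=H(\cZ_1\vee\cX_{n+1}\mid\cZ_0\vee\cX_n).
\end{align*}
Adjoining $\cX_{n+1}$ first gives $c_n=a_n+b_{n+1}$. Adjoining $\cZ_1$ first, and using shift invariance, gives
$$
c_{n+1}=b_{n+1}+H(\cX_{n+2}\mid\cZ_1\vee\cX_{n+1})=b_{n+1}+a_n.
$$
So $c_n$ is constant. Since $c_0=h^Z_\chi$, we obtain
\begin{equation}\label{ab}
h^Z_\chi=a_n+b_{n+1}\qquad(n\ge0).
\end{equation}
Clearly $a_n\le h^X_\chi$. By Lemma \ref{coding}(ii) there is a finite partition $\xi$ with $\cZ_1\subset\cZ_0\vee\xi$. The $\cX_n$ increase to the whole $\sigma$-algebra, so $b_n\le H(\xi\mid\cX_n)\to0$. Hence $h^Z_\chi\le h^X_\chi$ for every root. But $\sg^v$ has the same entropy on $Z$ as on $X$. Applying (\ref{formula}) to $v$ and $-v$, for any regular $v$, we conclude that
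\begin{equation}\label{equal}
h^Z_\chi=h^X_\chi\qquad\text{for all }\chi\in\cR.
\end{equation}

Now let $\chi$ be as in the statement. The $\sigma$-algebras $\cZ_0\vee\cX_n$ and $\cZ_1\vee\cX_n$ are invariant under $\ker\chi$. By Lemma \ref{gap}(i), the nonzero values of $b_n$ are bounded away from zero. So there is $t\ge0$ with $b_n=0$ for all $n>t$. By (\ref{ab}) and (\ref{equal}),
$$
H(\cX_{n+1}\mid\cZ_0\vee\cX_n)=H(\cX_{n+1}\mid\cX_n)\qquad(n\ge t).
$$
For $f\in L^2(\cZ_0)$, Lemma \ref{indep} now gives $E(f\mid\cX_{n+1})=E(f\mid\cX_n)$ for all $n\ge t$. Letting $n\to\infty$, we get $f=E(f\mid\cX_t)$. Thus $\cZ_0\subset\cX_t$.
\end{proof}

\begin{thm}\label{main}
Let $\Lm$ be a polyhedral $k$-graph and let $\mu$ be a Parry measure on $\Lm^\Dl$. The following are equivalent.
\begin{itemize}
\item[(i)] $\Lm^\Dl$ has no rank one factor.
\item[(ii)] For every form $\chi$, the group $\ker\chi$ has finitely many ergodic components in $(\Lm^\Dl,\mu)$.
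\item[(iii)] Every measurable equivariant map from $(\Lm^\Dl,\mu)$ to a polyhedral subshift agrees almost everywhere with a continuous equivariant map.
\end{itemize}
These conditions hold whenever $\Lm^\Dl$ admits a set of roots that contains no pair $\pm\chi$.
\end{thm}

\begin{proof}
Write $X=\Lm^\Dl$. The equivalence of (i) and (ii), and the last assertion, follow from Proposition \ref{rankone}.

Assume (ii), and let $\Phi:X\to Y$ be as in (iii). Choose a common set of roots $\cR$ for $X$ and $Y$. By Proposition \ref{key} there is $t$ such that the finite valued function $x\mapsto\Phi(x)_0$ is $\cX_{\chi\le t}$-measurable for all $\chi\in\cR$. By Corollary \ref{local} it agrees almost everywhere with a locally constant function $\varphi$. Then $\Phi$ agrees almost everywhere with the block code $x\mapsto(\varphi(\sg^nx))_n$. This code takes its values in $Y$, because $Y$ is closed and $\mu$ has full support.

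Suppose that (ii) fails for $\chi$. Then there are uncountably many sets invariant under $\ker\chi$, modulo null sets. There are only countably many clopen sets, so some invariant set $G$ is not almost equal to a clopen set. Let $Y\subset\{0,1\}^{\Z^k}$ consist of the configurations that are constant on the level sets of $\chi$. It is polyhedral with roots $\pm\chi$. The map $\Phi(x)_n=1_G(\sg^nx)$ violates (iii).
\end{proof}

\begin{cor}\label{morita}
Let $\Lm$ and $\Lm'$ be polyhedral $k$-graphs, and suppose that $\Lm^\Dl$ has no rank one factor. Then every isomorphism of measure-preserving actions $(\Lm^\Dl,\mu)\to(\Lm'^\Dl,\mu')$ agrees almost everywhere with a topological conjugacy. If such an isomorphism exists, then $C^*(\Lm)$ is strongly Morita equivalent to $C^*(\Lm')$. In the irreducible case the same is true of the stable Ruelle algebras.
\end{cor}

\begin{proof}
Condition (ii) of Theorem \ref{main} passes to $\Lm'$. So the isomorphism and its inverse both agree almost everywhere with continuous maps. These are mutually inverse, since the measures have full support.

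Recall that the stable groupoid $G_s$ is the inductive limit of the relations $G_{s,m}$ of agreement on $m+\N^k$. A block code maps $G_{s,m}$ into $G_{s,m+n}$ for a fixed $n$. A conjugacy therefore induces an isomorphism of the topological groupoids $G_s\times\Z^k$. By \cite[Theorem 5.6]{kp2}, this groupoid is equivalent to the path groupoid, whose $C^*$-algebra is $C^*(\Lm)$, and in the irreducible case $R_s$ is strongly Morita equivalent to $C^*(\Lm)$. Now apply \cite[Theorem 2.8]{mrw}.
\end{proof}

In particular, the $K$-groups of $C^*(\Lm)$ are invariants of the measure-preserving action among such $k$-graphs. The example in the introduction shows that this fails when $k=1$.

\begin{rem}\label{six}
The polyhedral hypothesis cannot be dropped. Consider the $2$-graph with one vertex whose paths of degree $(m,n)$ are the integers $0\le j<2^m3^n$, composed by mixed radix concatenation. Its path space consists of the two-sided expansions in base $6$, and the generators act as multiplication by $2$ and by $3$. With its Parry measure it is isomorphic to the $6$-adic solenoid. Every nonzero element of $\Z^2$ acts ergodically, so there is no rank one factor. Multiplication by $5$ is a measurable equivariant self-map. It is not almost everywhere equal to a continuous map, because it sends $0.11\ldots10$ to $0.55\ldots50$ and $0.11\ldots12$ to $1.00\ldots04$, and later digits do not affect the units digit of either product.
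\end{rem}

\section{Latin squares}\label{latin}

Our first family consists of $2$-graphs with one vertex. Those of a given size cannot be told apart by any single shift in the positive quadrant, but we shall see that for prime size the full action tells them all apart.

Let $(Q,*)$ be a Latin square of order $p\ge2$. Thus $|Q|=p$, and in the equation $u*w=z$ any two entries determine the third. Let $\Lm_Q$ be the $2$-graph with one vertex, edges $f_u$ of degree $e_1$ and $g_u$ of degree $e_2$ for $u\in Q$, and factorisation rules
$$
f_ug_w=g_uf_{u*w}.
$$
In a two-sided path, the edges $x(n,n+e_1)$ and $x(n,n+e_2)$ carry the same label $x_n$. So $\Lm_Q^\Dl$ is conjugate to
$$
X_Q=\{x\in Q^{\Z^2}:x_{n+e_2}=x_n*x_{n+e_1}\text{ for all }n\},
$$
and we work with this presentation. For the Parry measure, the entries along a row are independent and uniform. If $v\ge e$, then $\sg^v$ is the uniform Bernoulli shift on $p^{v_1+v_2}$ symbols. The group $Q=\Z/2$ gives Ledrappier's example (cf.\ \cite{prw}).

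\begin{thm}\label{latinthm}
For every Latin square $Q$, the $2$-graph $\Lm_Q$ is polyhedral and $X_Q$ has no rank one factor. If $|Q|$ is prime, then every isomorphism of measure-preserving actions $\Phi:X_Q\to X_{Q'}$ is given almost everywhere by
$$
\Phi(x)_n=\varphi(x_{n+m}),
$$
where $m\in\Z^2$ and $\varphi:(Q,*)\to(Q',*)$ is an isomorphism.
\end{thm}

\begin{proof}
Put $\chi_1(n)=-n_1$, $\chi_2(n)=-n_2$ and $\chi_3(n)=n_1+n_2$. For $t\in\Z^3$ let $T(t)$ be the triangle $\{n:\chi_i(n)\le t_i\text{ for all }i\}$, and write $|t|=t_1+t_2+t_3$. The triangle is nonempty exactly when $|t|\ge0$, and then each side has $|t|+1$ points.

In a translate of $\{0,e_1,e_2\}$, any two entries determine the third. Hence a nonempty $T(t)$, together with one point on the new side of $T(t+e_i)$, codes $T(t+e_i)$. Likewise $\{\chi_i\le t_i\}$, together with one point of the next line, codes that line. Adding a neighbouring point to a connected set either leaves the enclosing triangle unchanged or increases one $t_i$ by one. By induction, $X_Q$ is polyhedral with roots $\chi_1,\chi_2,\chi_3$ and $\rho=0$. No two roots are opposite, so there is no rank one factor by Theorem \ref{main}.

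The finitely many ergodic components of $\ker\chi_i$ are permuted by $\sg^e$, which is mixing. So $\ker\chi_i$ is ergodic. We have $h_{\chi_i}\le\log p$ for each $i$, and (\ref{formula}) with $v=\pm e$ shows that equality holds.

Next we claim that
\begin{equation}\label{tri}
\bigcap_{i=1}^3\cX_{\chi_i\le t_i}=\cX_{T(t)}\qquad(t\in\Z^3).
\end{equation}
A triangle is coded by its bottom row, so $\cX_{T(t)}$ has $p^{|t|+1}$ atoms of equal measure when $|t|\ge-1$. It follows that
$$
H(\cX_{T(t+e_i)}\mid\cX_{T(t)})=H(\cX_{T(t+e_i)}\mid\cX_{\chi_i\le t_i}),
$$
both sides being $\log p$ if $|t|\ge-1$ and $0$ otherwise. Let $f\in L^2$ be measurable with respect to the left side of (\ref{tri}). By Lemma \ref{indep}, $E(f\mid\cX_{T(t')})$ is the same for all $t'\ge t$. Letting the triangles exhaust the plane proves the claim.

Now let $p$ be prime and let $\Phi$ be an isomorphism. Comparing entropies gives $|Q'|=p$. Fix a root $\chi$, write $\cX_j=\cX_{\chi\le j}$, and let $\cY_j$ be the pullback under $\Phi$ of the corresponding $\sigma$-algebra of $X_{Q'}$. By Proposition \ref{key} for $\Phi$ and $\Phi^{-1}$, there is $N$ with $\cX_{-N}\subset\cY_0\subset\cX_N$. The $\cX_j$ increase strictly, so there is a least $j$ with $\cY_0\subset\cX_j$. Then
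$$
\cX_{j-1}\subsetneq\cX_{j-1}\vee\cY_0\subset\cX_j .
$$
By Lemma \ref{gap}(ii), the conditional entropies of these two steps are logarithms of integers whose product is $p$. Hence $\cX_j=\cX_{j-1}\vee\cY_0$. Shifting gives $\cX_{j-i}=\cX_{j-i-1}\vee\cY_{-i}$ for all $i$. So $\cX_j=\cX_{j-i}\vee\cY_0$ for all $i\ge0$, and for large $i$ this says that $\cX_j=\cY_0$.

Do this for each root and apply (\ref{tri}) in both systems. We find that the function $x\mapsto\Phi(x)_0$ generates $\cX_{T(t)}$ for some $t$. This $\sigma$-algebra has $p$ atoms, so $T(t)$ is a single point $m$. Thus $\Phi(x)_0=\varphi(x_m)$ for a bijection $\varphi$. Equivariance gives the stated formula, and the defining relations show that $\varphi$ preserves $*$.
\end{proof}

\section{Buildings}\label{build}

In this last section we show that the measure-preserving action of an $\tilde A_2$ lattice determines the lattice. Once Corollary \ref{morita} has been applied, the argument is combinatorial. We refer to \cite{ab} for the basic theory of buildings.

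Let $\cB$ be a thick, locally finite building of type $\tilde A_2$, with its complete system of apartments. Each edge lies in $q+1\geq3$ chambers, and the link of each vertex is a projective plane of order $q$. Let $\Gamma$ be a group of type rotating automorphisms that acts freely on the vertices with finitely many orbits. We do not assume that $\cB$ is a Bruhat-Tits building; see \cite{cmsz} for examples where it is not.

Let $\Ap$ be the triangulated plane with vertex set $\Z^2$ whose walls are the level sets of
$$
\cR=\{\pm n_1,\ \pm n_2,\ \pm(n_1+n_2)\}.
$$
The vertex $n$ has type $n_1-n_2$ modulo $3$. A \emph{flat} is a type rotating isomorphism of $\Ap$ onto an apartment of $\cB$. Let $X_\Gamma$ be the set of $\Gamma$-orbits of flats, on which $\Z^2$ acts by translation. Two points of $X_\Gamma$ \emph{agree} on a connected subcomplex of $\Ap$ if they have representatives that agree there. We use two standard facts.
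\begin{itemize}
\item[(B1)] Two flats that agree on a subcomplex containing a chamber agree on the intersection of all half-planes $\{\chi\le t\}$ containing it. We call this intersection the convex hull.
\item[(B2)] Let $x$ be a flat and let $\epsilon$ be an edge of the wall $\chi=t$. Each of the $q$ chambers that contain $x(\epsilon)$ and do not lie in $x(\{\chi\le t\})$ lies in a flat that agrees with $x$ on $\{\chi\le t\}$.
\end{itemize}

By \cite[\S7]{rs}, the $\Gamma$-orbits of restrictions of flats to the parallelograms $[0,n+e]$ are the paths of degree $n$ in a $2$-graph $\Lm_\Gamma$. Since $\Gamma$ acts freely on vertices, $\Lm_\Gamma^\Dl=X_\Gamma$. Each vertex of $\Lm_\Gamma$ receives and emits $q^2$ edges of each colour. So the measure that gives equal mass to all paths of a given degree is a Parry measure, and we equip $X_\Gamma$ with it. By freeness, points that agree on each of a chain of overlapping parallelograms agree on their union. Hence (B1) shows that $\Lm_\Gamma$ is polyhedral with roots $\cR$.

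A function on $X_\Gamma$ \emph{depends only on} $K$ if it takes the same value at points that agree on $K$. A \emph{polygon} is a bounded convex subcomplex of $\Ap$ that contains a chamber.

\begin{lem}\label{moves}
Let $f$ be a locally constant function on $X_\Gamma$.
\begin{itemize}
\item[(i)] Let $K$ be a polygon. If $f$ depends only on $\{\chi\le\max_K\chi\}$ for each $\chi\in\cR$, then $f$ depends only on $K$.
\item[(ii)] Let $\alpha$, $\beta$ and $\alpha+\beta$ be roots. If $f$ depends only on $\{\alpha\le s\}$, and also only on $\{\beta\le t\}$, then $f$ depends only on $\{\alpha+\beta\le s+t\}$.
\item[(iii)] If $f$ depends only on each of two adjacent chambers, then it depends only on their common edge.
\end{itemize}
\end{lem}

\begin{proof}
(i) Let $x$ and $y$ be flats that agree on $K$. Take a chamber $c$ adjacent to $K$ across a wall $\chi=\max_K\chi$. By (B2), we can alter $x$ outside $\{\chi\le\max_K\chi\}$ so that it agrees with $y$ on $c$. This does not change $f(x)$. By (B1), the new flat agrees with $y$ on the convex hull of $K\cup c$, a polygon for which the hypothesis still holds. Repeating this step, we can make $x$ agree with $y$ on any given bounded set. Hence $f(x)=f(y)$.

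(ii) The function $f$ depends only on some bounded set. So it suffices to show that if $u\ge s+t$ and $f$ depends only on $\{\alpha+\beta\le u+1\}$, then $f$ depends only on $\{\alpha+\beta\le u\}$. Increasing $s$, we may assume that $u=s+t$. Choose coordinates in $\Ap$ so that $\alpha=n_1$, $\beta=n_2$ and $s=t=0$.

Let $K=\{n_1\le0,\ n_2\le0,\ n_1+n_2\ge-N\}$ with $N$ large, and let $K_i$ be the convex hull of $K\cup\{e_i\}$. By (i), $f$ depends only on $K_1$, and also only on $K_2$. Consider the flats $x$ with a given restriction to $K$. By (B1), $f(x)$ is a function of $x(e_1)$, and also a function of $x(e_2)$.

In the link of $x(0)$, the vertices $x(-e_1)$ and $x(-e_2)$ form a flag $(P_0,l_0)$. By (B2), the vertices $x(e_1)$ and $x(e_2)$ can form any flag $(P,l)$ with $P\notin l_0$ and $P_0\notin l$. Two points off $l_0$ that are not collinear with $P_0$ lie on such a line $l$. Two points off $l_0$ that are collinear with $P_0$ can each be joined in this way to a third. So $f$ is constant on these flats. Thus $f$ depends only on $K$, which lies in $\{\alpha+\beta\le0\}$.

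(iii) Let $c$ and $c'$ be the chambers, and let the flats $x$ and $y$ agree on the common edge. Choose a chamber on the image of that edge other than $x(c)$ and $y(c)$. By (B2), we can alter $x$ and $y$, without changing them on $c$, so that both send $c'$ to this chamber. Hence $f(x)=f(y)$.
\end{proof}

\begin{pro}\label{ergodic}
For each root $\chi$, every locally constant function on $X_\Gamma$ that is invariant under $\ker\chi$ is constant. Hence $X_\Gamma$ has no rank one factor.
\end{pro}

\begin{proof}
Let $f$ be such a function. Translating along $\ker\chi$ shows that $f$ depends only on $\{\chi'\le t\}$, for every root $\chi'\ne\pm\chi$ and every $t$. Each of $\pm\chi$ is a sum of two such roots, so by Lemma \ref{moves}(ii) the same holds for $\pm\chi$. By parts (i) and (iii) of that lemma, $f$ depends only on $\epsilon$, for every edge $\epsilon$ of $\Ap$. Any two chambers of $\cB$ are joined by a gallery, so the value of $f$ at a flat $x$ depends only on the type of $x(0)$. A generator of $\ker\chi$ changes this type, and therefore $f$ is constant. The last assertion follows from Proposition \ref{rankone}.
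\end{proof}

\begin{thm}\label{mostow}
Let $(\cB,\Gamma)$ and $(\cB',\Gamma')$ be as above, and let $\Phi:X_\Gamma\to X_{\Gamma'}$ be an isomorphism of measure-preserving actions of $\Z^2$. Then there are $m\in\Z^2$ and a type rotating isomorphism $\psi:\cB\to\cB'$ such that $\psi\Gamma\psi^{-1}=\Gamma'$ and
$$
\Phi(x)=\psi\circ\sg^m(x)\quad\text{almost everywhere.}
$$
\end{thm}

\begin{proof}
By Proposition \ref{ergodic} and Corollary \ref{morita}, we may assume that $\Phi$ is a conjugacy. For a root $\chi$, let $R_{\chi,t}$ be the relation on $X_\Gamma$ of agreement on $\{\chi\le t\}$. Let $R'_{\chi,t}$ be the pullback under $\Phi$ of the corresponding relation on $X_{\Gamma'}$.

\emph{Step 1: for each root $\chi$ there is $t_\chi\in\Z$ with $R'_{\chi,t}=R_{\chi,t+t_\chi}$ for all $t$.}

We drop $\chi$ from the notation for the relations. Since $\Phi$ and $\Phi^{-1}$ are block codes, there is $N$ with $R_{t+N}\subset R'_t\subset R_{t-N}$ for all $t$. Let $j$ be the least integer with $R_j\subset R'_0$. Fix an edge $\epsilon$ of the wall $\chi=j-1$, and let $c$ be the chamber of $\{\chi\le j-1\}$ that contains it. By (B1) and (B2), the $R_{j-1}$-class of $x$ splits into $q$ classes of $R_j$, indexed by the chambers on $x(\epsilon)$ other than $x(c)$. The relation $R'_0$ groups these $q$ chambers into blocks. Call the resulting partition $\pi(x)$.

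The function $\pi$ is locally constant. Indeed, two points in one $R_{j-1}$-class are related by $R'_{j-1-N}$. By (B1) in $\cB'$, they are related by $R'_0$ exactly when their images agree on a fixed bounded gallery in $\{\chi\le0\}$. The restriction of $\Phi(y)$ to this gallery is a locally constant function of $y$ that depends only on $\{\chi\le j\}$. By compactness and (B1), it is determined by a bounded part of $y$ in $\{\chi\le j-1\}$ and by the chamber that indexes the $R_j$-class of $y$.

We claim that $\pi$ depends only on $c$. Consecutive edges of the wall are mapped by a flat to a point and a line that are not incident, in the link of their common vertex. The chambers on the two edges which lie in a common half-apartment correspond under the perspectivity between this point and this line. So $\pi(x)$ can be computed from the partition at any distant edge of the wall, by composing perspectivities that depend only on the intervening part of the wall. As $\pi$ is locally constant and the construction commutes with $\ker\chi$, it follows that $\pi$ depends only on $\{\chi'\le\max_c\chi'\}$ for each root $\chi'\ne\pm\chi$. The same holds for $\chi'=\chi$ by definition. Finally, write $-\chi=\alpha+\beta$ with $\alpha,\beta\in\cR$. All three of these roots attain their maxima on $c$ at the vertex opposite to $\epsilon$, so Lemma \ref{moves}(ii) covers $\chi'=-\chi$. The claim now follows from Lemma \ref{moves}(i).

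Thus each pair consisting of a chamber of $\cB$ and one of its edges carries a partition of the other chambers on that edge. These partitions are respected by all perspectivities in the links. In any projective plane, the group of projectivities of a line is $3$-transitive on its points. So each partition is invariant under a $2$-transitive group, and has either one block or $q$ blocks. The number of blocks of $\pi(x)$ is constant by Proposition \ref{ergodic}, and it is not $1$ by the choice of $j$.

Therefore $R_{j-1}\cap R'_0=R_j$. Translating gives $R_{j-i-1}\cap R'_{-i}=R_{j-i}$ for all $i$. Hence $R_{j-i}\cap R'_0=R_j$ for all $i\ge0$, and for large $i$ this says that $R'_0=R_j$. We take $t_\chi=j$.

\emph{Step 2: there is $m\in\Z^2$ with $t_\chi=\chi(m)$ for all $\chi\in\cR$.}

Let $\alpha$, $\beta$ and $\alpha+\beta$ be roots, and let $c$ be the chamber at $0$ on which $\alpha,\beta\le0$. Let $f(x)$ be the $\Gamma'$-orbit of the restriction of $\Phi(x)$ to $c$. By Step 1 and Lemma \ref{moves}(ii), $f$ is constant on the classes of $R_{\alpha+\beta,\,t_\alpha+t_\beta}$. By (B2), it is not constant on the classes of $R'_{\alpha+\beta,\,-1}$. So $t_\alpha+t_\beta\ge t_{\alpha+\beta}$. The same argument for $\Phi^{-1}$ gives the opposite inequality. Additivity on all such triples implies that $\chi\mapsto t_\chi$ is linear, as required.

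Replacing $\Phi$ by $\Phi\sg^{-m}$, we may assume that every $t_\chi$ is zero.

\emph{Step 3: construction of $\psi$.}

Apply Lemma \ref{moves}(i) and (iii) to $\Phi$ and to $\Phi^{-1}$. We find that two points agree on a given chamber, or on a given edge, if and only if their images do. Orient the edges of $\cB$ so that they raise the type by one, and let $E$ be the set of their $\Gamma$-orbits. Define $E'$ in the same way. The oriented edges of $\Ap$ have directions $u_1=e_1$, $u_2=e_2-e_1$ and $u_3=-e_2$. Reading flats on edges of direction $u_i$, we see that $\Phi$ induces a bijection $g_i:E\to E'$.

Say that $\epsilon\in E$ \emph{precedes} $\epsilon'\in E$ if they are represented by consecutive sides of a chamber. The edges into and out of a vertex are the lines and points of its link, and this relation is incidence. For $i\ne j$, the pairs $(\epsilon,\epsilon')$ in the relation are exactly those read by flats on the edges $[-u_j,0]$ and $[0,u_i]$. So $(g_j,g_i)$ carries the relation on $E$ onto that on $E'$. A point of a projective plane is determined by the lines through it, so an edge is determined by its predecessors. Hence $g_1=g_2=g_3$; call this map $g$.

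Two edges start at the same vertex exactly when they have a common predecessor, and dually for their ends. It follows that $g$ is an isomorphism between the quotients of the $1$-skeleta. Because $\Phi$ respects agreement on chambers, $g$ matches the loops that bound chambers. A building is simply connected, so its $1$-skeleton is the cover of the quotient graph corresponding to the normal subgroup generated by these loops. Therefore $g$ lifts to an isomorphism of $1$-skeleta that conjugates $\Gamma$ onto $\Gamma'$. Buildings are flag complexes, so the lift extends to an isomorphism $\psi:\cB\to\cB'$, which is type rotating since it preserves orientations. For every flat $x$, the flats $\psi\circ x$ and $\Phi(x)$ have the same projection to the quotient graph. So they define the same point of $X_{\Gamma'}$.
\end{proof}

\end{document}
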